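\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.55cm]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\bP}{\mathbf P}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\pt}{\mathrm{pt}}

\title[Easy testability is undecidable]{Easy testability of graph and hypergraph properties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A property of $k$-uniform hypergraphs is easily testable if it can be tested with a number of edge queries polynomial in $1/\eps$. A central problem in property testing is to characterize these properties. We show that there is no effective characterization, even for graph properties given by a bounded number of forbidden induced subgraphs. For every $k\ge2$ there is a fixed finite family $\cF_0$ such that it is undecidable, and in fact $\Sigma^0_2$-complete, whether forbidding $\cF_0$ and one further given hypergraph yields an easily testable property. We also show that finite forbidden families realize every efficiently computable growth rate between polynomial and exponential, up to polynomial changes in $\eps$ and in the number of queries. Both results hold for one-sided and for two-sided error.
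\end{abstract}
\maketitle

\section{Introduction}

The theory of property testing for dense graphs and hypergraphs, begun by Goldreich, Goldwasser and Ron~\cite{GGR98}, has been guided by two classification problems. Which properties can be tested with a number of queries independent of the size of the input? And for which of them is this number polynomial in the required accuracy? The first problem has been solved. In this paper we show that the second one has no algorithmic solution.

We write \emph{$k$-graph} for $k$-uniform hypergraph. An $n$-vertex $k$-graph is \emph{$\eps$-close} to a property $\bP$ if it can be turned into a member of $\bP$ by adding and deleting at most $\eps n^k$ edges. Otherwise it is \emph{$\eps$-far} from $\bP$.

\begin{definition}[Easy testability]
An \emph{$(n,\eps)$-tester} for $\bP$ is a randomized algorithm which queries $k$-sets of an $n$-vertex $k$-graph $H$, possibly adaptively, and
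\begin{enumerate}[label=\rm(\roman*)]
\item accepts with probability at least $2/3$ if $H\in\bP$,
\item rejects with probability at least $2/3$ if $H$ is $\eps$-far from $\bP$.
\end{enumerate}
It has \emph{one-sided error} if the probability in {\rm(i)} is $1$. Let $q_\bP(\eps)$ be the least positive integer $q$ such that for every $n$ some $(n,\eps)$-tester makes at most $q$ queries. Define $q^1_\bP(\eps)$ in the same way for one-sided error. We call $\bP$ \emph{easily testable} if $q_\bP(\eps)$ is bounded by a polynomial in $1/\eps$.
\end{definition}

The properties with $q_\bP(\eps)<\infty$ for all $\eps>0$ were characterized by Alon, Fischer, Newman and Shapira~\cite{AFNS09} for graphs, and by Joos, Kim, K\"uhn and Osthus~\cite{JKKO} for all $k$. They include the property $\Forb(\cF)$ of having no induced copy of a member of $\cF$, for every family $\cF$ (see~\cite{AFKS00,RS09}). The general bounds come from regularity lemmas and are at least of tower type. The problem of characterizing the easily testable properties, especially the hereditary ones, has been raised repeatedly~\cite{AF15,CF13,GS21} and is the subject of the survey~\cite{GS25}.

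For one forbidden graph the answer is simple. Alon~\cite{Alo02} showed that excluding $F$ as a subgraph is easily testable exactly when $F$ is bipartite. Alon and Shapira~\cite{AS06} showed that $\Forb(\{F\})$ is not easily testable once $F$ has five or more vertices; for the small cases see also~\cite{AF15,GS19}. There is a similar classification for one forbidden $k$-graph~\cite{AS05,GT22}. For a finite family $\cF$ of graphs, Gishboliner and Shapira~\cite{GS21} gave a sufficient condition and a necessary condition which look very close. If $\cF$ contains a bipartite graph, a co-bipartite graph and a split graph, then $\Forb(\cF)$ is easily testable. If $\Forb(\cF)$ is easily testable, then $\cF$ contains a bipartite graph and a co-bipartite graph.

Our main result shows that no checkable condition closes the gap between the two.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a finite family $\cF_0$ of $k$-graphs for which the following problem is $\Sigma^0_2$-complete:
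\begin{center}
given a $k$-graph $F$, is $\bP=\Forb(\cF_0\cup\{F\})$ easily testable?
\end{center}
The same holds for one-sided error. The problem remains undecidable under the promise that either $q^1_\bP$ is polynomially bounded, or $q_\bP(\eps)\ge 2^{\eps^{-c}}$ for some $c>0$ and all small $\eps$.
\end{theorem}

A $\Sigma^0_2$-complete set is not recursively enumerable, and neither is its complement. Thus neither easy testability nor its failure can be characterized by the existence of a finite, verifiable certificate. Moreover, for every sound, effectively axiomatized theory there are easily testable properties of the above form which the theory cannot prove to be so, and likewise for properties which are not easily testable.

Our second result describes complexities which actually occur. For a function $g$ on the positive integers and a real $x\ge 1$ we write $g(x)=g(\lfloor x\rfloor)$. Logarithms are binary.

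\begin{theorem}\label{thm:rates}
Let $k\ge2$. Let $g$ be a non-decreasing integer-valued function with $\lfloor\log x\rfloor\le g(x)\le x$, such that $g(x)$ can be computed in time polynomial in $x$. Then there are a finite family $\cF$ of $k$-graphs and constants $c,C>0$ such that $\bP=\Forb(\cF)$ satisfies
\[
c\,g(\eps^{-c})\le \log q_\bP(\eps)\le\log q^1_\bP(\eps)\le C\,g(C/\eps)
\]
for all sufficiently small $\eps$. In particular, if $g(x^2)=O(g(x))$, then $\log q_\bP(\eps)=\Theta(g(1/\eps))$.
\end{theorem}

For example, there are finite families of graphs with query complexities
\[
(1/\eps)^{\Theta(\log^*(1/\eps))},\qquad 2^{\Theta((\log(1/\eps))^{\alpha})}\ \text{ for any rational }\alpha\ge1,\qquad 2^{\eps^{-\Theta(1)}}.
\]
The lower bounds in~\cite{Alo02,AS06,GS21} rest on Behrend-type constructions and are quasi-polynomial. Theorem~\ref{thm:rates} shows that there is no gap between polynomial and quasi-polynomial complexity.

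The finiteness of $\cF$ is the main point of both theorems. With infinitely many forbidden graphs one can prescribe the complexity by prescribing their sizes~\cite{AS08,GS20}. We know of no earlier finite family whose complexity is superpolynomial and has been determined up to a polynomial. Theorem~\ref{thm:main} does not exclude reformulations of easy testability which quantify over all input graphs, such as the container characterization of Carenini, Seth and Yoshida~\cite{CSY26}. It shows that no such condition can be decidable. In this respect it parallels the theorem of Hatami and Norine~\cite{HN11} on linear inequalities between homomorphism densities, though the methods are unrelated.

Our lower bound uses local rules to push a violation down a binary tree until it becomes exponentially rare. We take this idea from the recent disproof of polynomial removal for ordered binary matrices~\cite{OAI26} (see also~\cite{Wan26}). Here it has to work without an order on the vertices, and the depth of the tree has to be controlled by a computation. We also need a matching upper bound, valid for all input $k$-graphs.

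\medskip
Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:tools} introduces the structures we work with and states a general result (Theorem~\ref{thm:core}) which implies both theorems above. Section~\ref{sec:repair} proves a removal lemma for these structures, and Section~\ref{sec:encode} encodes them by $k$-graphs. The two bounds in Theorem~\ref{thm:core} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. In Section~\ref{sec:appl} we deduce Theorems~\ref{thm:main} and~\ref{thm:rates}.

\section{Proof sketch}\label{sec:sketch}

We first work with vertex-coloured bipartite graphs. Some of their vertices form a blow-up of a digraph, called the board, which records a computation. Each configuration of the computation is represented by a `cell' of the board, and some cells are marked. The remaining vertices are called points.

\subsection{Marked cells make testing hard}
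Suppose that $c_0,\dots,c_\ell$ are consecutive cells and that $b$ of $c_1,\dots,c_\ell$ are marked. We attach a set of points to each cell. Every point carries a string in $\{0,1\}^b$, which is recorded in its adjacencies to the board. A local rule passes adjacencies between points from each cell to the next. At the $j$th marked cell it does so only for points which agree in the $j$th bit. A final rule forbids adjacent points at $c_\ell$.

This last rule is violated only by points with equal strings, so about $2^{b/2}$ queries are needed to notice a violation. On the other hand, the offending edges are forced by the strings and the board, and these cannot be changed cheaply. The distance from the property turns out to be polynomial in the reciprocal of the size of the board.

\subsection{Nothing else makes testing hard}
Consider an arbitrary input with few violations. A part of the board which is represented by fewer than $\eps n$ vertices can be switched off at small cost. This leaves a board of size at most $1/\eps$. The rules are designed so that even an incomplete board only passes adjacencies along correct computations. If these have at most $b$ marked cells, then the forced adjacencies are described by $O(2^b/\eps^2)$ sets of points. We read off these sets from a sample and use them to repair the input.

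\subsection{Removing the colours}
To pass to uncoloured $k$-graphs we use a class of $k$-graphs which is defined by finitely many forbidden subgraphs, is easily testable, and in which the colours can be recovered from a bounded set of `guards'. If some guard colour is rare, we remove it, and all the rules then become vacuous. Finally, one additional forbidden $k$-graph bans one word from appearing in the computation. This word carries the input of the reduction.

\section{Concepts and tools}\label{sec:tools}

Throughout, $k\ge2$ is fixed. We write $S+v$ for $S\cup\{v\}$.

\subsection{Counting violations}
Consider a hereditary class of $k$-graphs or of coloured graphs. We say that it has \emph{witness size} $s$ if every non-member contains an induced non-member on at most $s$ vertices. Having fixed such an $s$, we define, for $H$ on $n$ vertices,
\[
d(H):=\sum_Y n^{-|Y|},
\]
where $Y$ ranges over the sets of at most $s$ vertices which induce a non-member. The following facts are immediate.
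\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If $X$ consists of $m$ independent random vertices, or is a random $m$-set, then $H[X]$ is a non-member with probability at most $m^sd(H)$.
\item\label{D2} A sample of $s$ independent random vertices induces a non-member with probability at least $d(H)/s$.
\item\label{D3} Changing $\gamma n^k$ of the $k$-sets of a $k$-graph $H$ increases $d(H)$ by at most $s\gamma$.
\end{enumerate}

The only result on testing which we need is due to Alon and Shapira~\cite{AS03}; see~\cite{BS24} for sharper bounds.

\begin{theorem}[\cite{AS03,BS24}]\label{thm:sat}
For every finite set $\Omega$ there is $C=C(k,|\Omega|)$ such that the following holds for all $0<\gamma<1$. Suppose that for each $k$-subset $e$ of an $n$-set $V$ some of the maps $e\to\Omega$ are prohibited. Suppose that every map $V\to\Omega$ has a prohibited restriction to more than $\gamma n^k$ of these subsets. Let $X\subseteq V$ be a random set of size $\min\{n,\lceil C\gamma^{-C}\rceil\}$. Then with probability at least $2/3$ every map $X\to\Omega$ has a prohibited restriction.
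\end{theorem}

\subsection{Programs and boards}
A \emph{stack machine} has a finite set of states, a finite alphabet, and a partial transition function
\[
(p,a_1,a_2)\mapsto(p',w_1,w_2).
\]
Here $p,p'$ are states, $a_1,a_2$ are letters, and $w_1,w_2$ are words of length at most two. A \emph{configuration} consists of a state and two words, called stacks, which may be infinite. The above transition applies if the state is $p$ and stack $i$ begins with $a_i$ for $i=1,2$. It replaces this letter by $w_i$ and changes the state to $p'$. A \emph{computation} is a sequence of configurations, each obtained from the previous one by such a move.

A \emph{program} $\Pi$ is a stack machine with one \emph{marked} state, such that no configuration in the marked state leads back to itself. In addition, $\Pi$ may specify one \emph{banned word}. Since the machine is deterministic,
\begin{equation}\label{eq:distinct}
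\text{a computation which ends in the marked state repeats no configuration.}
\end{equation}
Indeed, after a repetition the computation is periodic, so its last configuration would have occurred before. We fix a program $\Pi$ until Section~\ref{sec:appl}. All constants may depend on $\Pi$ and $k$.

A \emph{board} is a finite digraph in which every node has a \emph{kind}, and no arc joins two nodes of the same kind. The finite set $\Lambda$ of kinds consists of the following:
\begin{itemize}
\item the states of $\Pi$; nodes of these kinds are \emph{cells}, and a cell is \emph{marked} if its state is;
\item for each $i\in\{1,2\}$, a separate copy of the alphabet and of a spacer symbol $\bullet$; nodes of these kinds are \emph{$i$-nodes};
\item two further kinds, \emph{key} and \emph{stop}.
\end{itemize}
A cell $c$ \emph{reaches} an $i$-node $v$ \emph{through} a word $a_1\dots a_r$ if there is a directed walk from $c$ to $v$ whose inner nodes are $i$-nodes of kinds $a_1,\bullet,\dots,a_r,\bullet$. For the empty word this means that $cv$ is an arc. A pair $(c,c')$ of cells of kinds $p,p'$ is a \emph{step} if there is a transition $(p,a_1,a_2)\mapsto(p',w_1,w_2)$ such that, for $i=1,2$, some $i$-node is reached by $c$ through $a_i$ and by $c'$ through $w_i$. A \emph{run} is a sequence of cells in which every two consecutive terms form a step.

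A board is \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The out-neighbours of any node include at most one $1$-node, at most one $2$-node and at most one key.
\item\label{A2} For each cell $c$ there is at most one step $(c,c')$.
\item\label{A3} If $\Pi$ has a banned word $a_1\dots a_r$, then there is no induced directed path of $1$-nodes of kinds $a_1,\bullet,a_2,\dots,\bullet,a_r$.
\end{enumerate}
A step of an induced subboard is a step of the whole board. Hence induced subboards of admissible boards are admissible. If a cell has a key as an out-neighbour, we call it the key of the cell.

Suppose that \ref{A1} holds. From an $i$-node $v$ there is a unique maximal directed walk through $i$-nodes. Take its longest initial segment whose kinds are of the form $a_1,\bullet,a_2,\bullet,\dots$, in complete pairs. We say that $v$ \emph{stores} the word $a_1a_2\dots$, which may be empty or infinite. The configuration of a cell consists of its state and the words stored by its out-neighbours among the $1$-nodes and the $2$-nodes. A missing out-neighbour gives the empty word. By the definition of a step,
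\begin{equation}\label{eq:run}
\text{the configurations along a run form a computation.}
\end{equation}

For real $x\ge0$, let $\mu(x)$ be the largest number of marked terms in a run of an admissible board with at most $x$ nodes. By \eqref{eq:distinct} and \eqref{eq:run} we have $\mu(x)\le x$. We will prove that $\mu$ determines the query complexity of a suitable property.

\begin{theorem}\label{thm:core}
To every program $\Pi$ one can assign a $k$-graph property $\bP_\Pi$ such that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item $\bP_\Pi=\Forb(\cF)$ for a finite family $\cF$ which can be computed from $\Pi$.
\item If $\Pi$ has no banned word and $\Pi'$ is obtained from it by banning $w$, then $\bP_{\Pi'}=\bP_\Pi\cap\Forb(\{F_w\})$ for a $k$-graph $F_w$ which can be computed from $\Pi$ and $w$.
\item There is $C$ such that $q^1_{\bP_\Pi}(\eps)\le (C\,2^{\mu(C/\eps)}/\eps)^C$ for all $0<\eps<1$.
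\item There is $c>0$ such that $q_{\bP_\Pi}(cx^{-k})\ge c\,2^{\mu(x)/2}$ for all $x\ge1$.
\end{enumerate}
\end{theorem}

\subsection{Valid bigraphs}
A \emph{bigraph} is a graph in which each vertex has a \emph{side} in $\{0,1\}$ and a kind in $\Lambda\cup\{\pt\}$, and every edge joins opposite sides. Vertices of kind $\pt$ are \emph{points}, and all others are \emph{tags}. A bigraph is \emph{valid} if it satisfies the five rules below. Each rule uses notions which are well defined once the earlier rules hold.

\begin{enumerate}[label=(R\arabic*),series=rules]
\item\label{R1} If two tags have a common neighbour, and all three are of the same kind, then the two tags have the same neighbourhood.
\end{enumerate}
Consider the subgraph induced by the tags of one kind. Its components with at least one edge are complete bipartite, and we call them \emph{nodes} of that kind. For nodes $\nu,\nu'$ of different kinds, draw an arc from $\nu$ to $\nu'$ if side $0$ of $\nu$ is adjacent to side $1$ of $\nu'$. This defines the board of the bigraph. Let $U(\nu)$ be the set of points with a neighbour in $\nu$.

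\begin{enumerate}[resume*=rules]
\item\label{R2} The board is admissible, and $U(c)\cap U(c')=\emptyset$ for distinct cells $c,c'$.
\item\label{R3} If $c$ is a cell and two points of $U(c)$ have a common neighbour in $U(c)$, then they have the same neighbours among all points.
\end{enumerate}
The components with at least one edge of the subgraph induced by $U(c)$ are complete bipartite. We call them the \emph{blocks} of $c$. For a block $A$, let $U(A)$ be the set of points with a neighbour in $A$. Note that
\begin{equation}\label{eq:block}
U(A)\cap U(c)=A\quad\text{for every block $A$ of $c$.}
\end{equation}
Let $A$ be a block of $c$ and let $(c,c')$ be a step. A pair of points $x,y\in U(A)$ on opposite sides is \emph{demanded} by $A$ if at least one of them lies in $U(c')$, and either
\begin{itemize}
\item $c'$ is unmarked, or
\item $c'$ is marked and has a key $z$, and $U(z)$ contains both or neither of $x,y$.
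\end{itemize}

\begin{enumerate}[resume*=rules]
\item\label{R4} Every demanded pair is an edge.
\item\label{R5} A cell which has a stop as an out-neighbour has no blocks.
\end{enumerate}

Let $B'$ be an induced subgraph of a valid bigraph $B$. The nodes of $B'$ are the traces of those nodes of $B$ which retain an edge. Similarly, the blocks of a surviving cell are the traces of those of its blocks which retain an edge. The sets $U(\cdot)$ are obtained by restriction, the board of $B'$ is an induced subboard of the board of $B$, and a pair demanded in $B'$ is demanded in $B$. We use these facts without further mention. They show that validity is hereditary.

If a bigraph is not valid, then the first rule which fails does so on a bounded number of nodes, blocks and further vertices. Each node or block can be represented by one edge. So the class of valid bigraphs has a witness size $s_0$ which can be computed from $\Pi$.

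\section{Bigraphs with few violations can be repaired}\label{sec:repair}

The following removal lemma is the main step towards Theorem~\ref{thm:core}(iii).

\begin{lemma}\label{lem:repair}
There is $C$ such that the following holds for all $0<\eps<1/2$. Let $B$ be an $n$-vertex bigraph with $d(B)\le(\eps\,2^{-\mu(1/\eps)}/C)^C$. Then $B$ can be made valid by deleting at most $2\eps n$ vertices and changing at most $3\eps n^2$ pairs.
\end{lemma}

\begin{proof}
With $C_1$ a sufficiently large constant, put
\[
b:=\mu(1/\eps),\qquad M:=2^{b+1}\eps^{-2},\qquad \eta:=\frac{\eps^3}{4M},\qquad m:=\lceil C_1\eta^{-2}\rceil .
\]

\smallskip\noindent\textbf{Step 1:} \emph{Choosing a sample.}
A vertex set is \emph{simple over} a set $Y$ if it consists of all vertices of a given kind and side which have prescribed adjacencies to at most three given vertices of $Y$. Let $S$ consist of $m$ independent random vertices. Call a vertex $v$ \emph{typical} if $B[S+v]$ is valid and $S$ meets every set of size at least $\eta n$ which is simple over $S+v$. Call an ordered pair $(u,v)$ \emph{typical} if $u$ and $v$ are typical and $B[S+u+v]$ is valid.

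There are $O(m^3)$ ways to specify a simple set in terms of the sampled vertices and $v$. Each specification leaves at least $m-3$ independent samples unused. Together with \ref{D1}, this shows that a random pair fails to be typical with probability at most
\[
(m+2)^{s_0}d(B)+O(m^3)(1-\eta)^{m-3}\le\eps,
\]
provided that first $C_1$ and then $C$ are chosen large enough. Fix $S$ such that at most $\eps n^2$ ordered pairs are not typical. Then at most $\eps n$ vertices are not typical. Since some vertex is typical, $B[S]$ is valid and every vertex of $S$ is typical.

In each node and each block $X$ of $B[S]$ fix an edge, and call its ends the \emph{representatives} of $X$. For a typical vertex $v$, the set $X$ extends to a node or block of $B[S+v]$. We say that $v$ \emph{belongs to} $X$, or that $v\in U(X)$, if this holds for the extension. These statements depend only on the kind and side of $v$ and on its adjacencies to representatives. In particular, they have the same meaning in $B[S+u+v]$ for a typical pair $(u,v)$. A typical vertex belongs to at most one node or block.

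Call $X$ \emph{heavy} if at least $\eps n$ typical vertices belong to it. There are at most $1/\eps$ heavy nodes and blocks. Let $D$ be the board induced by the heavy nodes. It is admissible. For the rest of the proof, a pair of typical points is \emph{$D$-demanded} by a block if it satisfies the definition of a demanded pair for a step of $D$ and, in the marked case, a key in $D$.

\smallskip\noindent\textbf{Step 2:} \emph{Choosing the blocks to keep.}
In this step all sets are taken in $B[S]$. Let $A$ be a block of $c$ and let $(c,c')$ be a step of $D$. A \emph{child} of $A$ is a block of $c'$ which contains a pair $D$-demanded by $A$. Let $\cB$ consist of the heavy blocks of the cells of $D$ and all their descendants. We claim that
\begin{equation}\label{eq:count}
|\cB|\le M.
\end{equation}

By \ref{A2}, the cell $c'$ is determined by $A$. If $c'$ is marked, then the pairs in $U(c')$ which are $D$-demanded by $A$ form at most two complete bipartite graphs. So $A$ has at most two children. If $c'$ is unmarked, then these pairs form one complete bipartite graph, so $A$ has at most one child $A'$. In this case $U(A)\subseteq U(A')$. Indeed, for $y\in U(A)$ there is $x\in A'\cap U(A)$ on the opposite side, and $xy$ is an edge by \ref{R4}.

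By \eqref{eq:block}, two blocks $A,A'$ of the same cell with $U(A)\subseteq U(A')$ are equal. Hence, starting from any block and passing to children in unmarked cells for as long as possible, we meet at most one block of each cell. This gives at most $1/\eps$ blocks, and together they have at most two children in marked cells. Every line of descent follows a run of $D$, so it enters a marked cell at most $b$ times. Thus a block has at most $\eps^{-1}(1+2+\dots+2^b)$ descendants, including itself. This proves \eqref{eq:count}.

\smallskip\noindent\textbf{Step 3:} \emph{Deleting vertices.}
Choose a block $A\in\cB$, a cell $c$ of $D$, a node $z$ of $D$ and a side. Divide the typical points of $U(A)\cap U(c)$ on that side into two sets, according to membership of $U(z)$. In total this defines at most $4M\eps^{-2}$ sets. Each consists of the typical vertices of a simple set over $S$, so it has fewer than $\eta n$ elements if it misses $S$.

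Delete all of these sets which miss $S$, and all vertices which are not typical. At most $2\eps n$ vertices are deleted. The set $V^*$ of remaining vertices contains $S$ and has the following property.
\begin{equation}\label{eq:copy}
\begin{minipage}[c]{0.86\textwidth}\em
Let $A,c,z$ be as above and let $v\in V^*\cap U(A)\cap U(c)$. Then there is $v'\in S\cap U(A)\cap U(c)$ on the same side as $v$ such that $v'\in U(z)$ if and only if $v\in U(z)$.
\end{minipage}
\end{equation}

\smallskip\noindent\textbf{Step 4:} \emph{Defining the new bigraph.}
Suppose that $u\in V^*$ belongs to a node of $D$ or to a block in $\cB$. Let $\rho(u)$ be the representative of that node or block on the side of $u$. Such a vertex $u$ \emph{governs} a pair $uv$ if $u$ is a tag, or if both $u$ and $v$ are points. We define a bigraph $B^*$ on $V^*$ by applying to each pair $u,v$ on opposite sides the first of the following clauses which fits.
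\begin{enumerate}[label=(\alph*)]
\item\label{ca} If one of the two vertices, say $u$, governs $uv$, then $uv\in B^*$ if and only if $\rho(u)v\in B$.
\item\label{cb} If $u,v$ are tags of the same kind, or both lie in $U(c)$ for a cell $c$ of $D$, then $uv\notin B^*$.
\item\label{cc} If $uv$ is $D$-demanded by a block in $\cB$, then $uv\in B^*$.
\item Otherwise $uv\in B^*$ if and only if $uv\in B$.
\end{enumerate}
Clause \ref{ca} is unambiguous. If both vertices govern $uv$, then \ref{R1} or \ref{R3}, applied in $B[S+v]$ and in $B[S+u]$, shows that $\rho(u)v$, $\rho(u)\rho(v)$ and $u\rho(v)$ have the same status in $B$.

\smallskip\noindent\textbf{Step 5:} \emph{$B^*$ is valid.}
By \ref{ca} and \ref{cb}, two tags of the same kind on opposite sides are adjacent in $B^*$ exactly when they belong to the same node of $D$. The neighbourhood of such a tag $u$ depends only on $\rho(u)$. So \ref{R1} holds, the board of $B^*$ is $D$, and its sets $U(\nu)$ are those of Step~1 restricted to $V^*$. Since all vertices of $V^*$ are typical, \ref{R2} follows.

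In the same way, two points of $U(c)$ on opposite sides are adjacent in $B^*$ exactly when they belong to the same block in $\cB$. So \ref{R3} holds, the blocks of $B^*$ correspond to the members of $\cB$, and the sets $U(A)$ are again those of Step~1. Rule \ref{R5} is inherited from $B[S]$.

For \ref{R4}, let $xy$ be $D$-demanded by $A\in\cB$ through the step $(c,c')$, where $x\in U(c')$. Let $z$ be the key of $c'$ if $c'$ is marked, and any node of $D$ otherwise.

Suppose first that $\{x,y\}=\{u,v\}$ and $u$ governs $uv$. Apply \eqref{eq:copy} to the block to which $u$ belongs, its cell, and $z$. We obtain $u'\in S$ in the same block and on the same side as $u$, which agrees with $u$ on $U(z)$. By \ref{R3} in $B[S+u]$ we have $u'\in U(A)$. Hence $u'v$ is demanded in the valid bigraph $B[S+v]$, and so $u'v\in B$. By \ref{R3} in $B[S+v]$ we get $\rho(u)v\in B$. Thus $xy\in B^*$.

Now suppose that neither vertex governs $xy$. If \ref{cb} applies, then $x,y\in U(A)\cap U(c')$. Let $x',y'\in S$ be given by \eqref{eq:copy} for $A,c',z$. Then $x'y'$ is $D$-demanded by $A$, so it lies in a child $A'\in\cB$ of $A$. Moreover, $xy'$ is demanded in $B[S+x]$, so $x$ belongs to $A'$. But then $x$ governs $xy$, a contradiction. Therefore \ref{cc} applies and $xy\in B^*$.

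\smallskip\noindent\textbf{Step 6:} \emph{Few pairs are changed.}
Let $(u,v)$ be a typical pair. As $B[S+u+v]$ is valid, clauses \ref{ca} and \ref{cc} do not change $uv$. Suppose that \ref{cb} removes the edge $uv$. Let $X$ be the node or block of $B[S+u+v]$ containing it.

If both $u$ and $v$ have a neighbour in $X\cap S$, then $X\cap S$ is a node or block of $B[S]$ to which both belong. It is not heavy, since otherwise \ref{ca} would apply. There are at most $\eps n^2$ such pairs.

Otherwise, say, $u$ has no neighbour in $X\cap S$. If $u$ is a tag, consider its neighbours of the same kind. If $u$ is a point of $U(c)$, consider the points adjacent both to $u$ and to the representative of $c$ on the side of $u$. In either case we obtain a set which contains $v$, is simple over $S+u$, and misses $S$. So for each $u$ there are fewer than $\eta n$ choices of $v$.

Including the pairs which are not typical, at most $(2\eps+\eta)n^2\le3\eps n^2$ pairs are changed.
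\end{proof}

\section{Bigraphs can be encoded by \texorpdfstring{$k$}{k}-graphs}\label{sec:encode}

In this section we define $\bP_\Pi$ and prove parts (i) and (ii) of Theorem~\ref{thm:core}.

\subsection{Colourings}
Let $J_0$ be the tree obtained by joining three paths of lengths $1$, $2$ and $|\Lambda|+3$ at a common end. Form a graph $J$ by adding one vertex for each $\lambda\in\Lambda\cup\{\pt\}$. The vertex $\lambda$ is adjacent to all other vertices of $J$ except for one vertex of $J_0$, and these exceptions are distinct. Then:
\begin{enumerate}[label=(J\arabic*)]
\item\label{J1} The sets $N[i]\cap V(J_0)$ with $i\in V(J)$ are distinct, non-empty, proper subsets of $V(J_0)$. Here $N[i]$ denotes the closed neighbourhood.
\item\label{J2} The identity is the only embedding of $J_0$ as an induced subgraph of $J$.
\end{enumerate}
For \ref{J2}, note that $J_0$ has no non-trivial automorphism, and that a new vertex would have degree more than three in any induced subgraph of order $|V(J_0)|$.

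The set of \emph{colours} is $\Omega:=V(J)\times\{0,1\}$, and the second coordinate of a colour is its \emph{side}. The colours in $V(J_0)\times\{0,1\}$ are \emph{guard colours}, and the others are \emph{proper}. One guard colour is designated the \emph{apex colour}. Put $h:=|\Omega|$ and $t:=hk$.

A \emph{colouring} of a $k$-graph $H$ is a map $\chi\colon V(H)\to\Omega$ such that
\begin{itemize}
\item a $k$-set on side $1$ is an edge if and only if its set of colours gives a clique of $J$,
\item a $k$-set on side $0$ is a non-edge if and only if its set of colours gives a clique of $J$.
\end{itemize}
Nothing is required of the \emph{crossing} $k$-sets, which meet both sides. A colouring is \emph{full} if it uses every guard colour at least $t$ times.

For $k=2$, the existence of a witness size in the next lemma is an instance of known results on generalized split graphs~\cite{Zve02}.

\begin{lemma}\label{lem:basis}
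The class of colourable $k$-graphs has a witness size $s_1$ which can be computed from $h$ and $k$.
\end{lemma}

\begin{proof}
Let $\cK_\sigma$ be the class of $k$-graphs with a colouring which uses only side $\sigma$. We first show that a minimal non-member $F$ of $\cK_\sigma$ has at most $a:=k(h+1)^2$ vertices. Call two vertices \emph{twins} if exchanging them is an automorphism. This is an equivalence relation, with at most $h$ classes in any member of $\cK_\sigma$. If $F$ has more than $h$ classes, then so has an induced subgraph on at most $h+1+\binom{h+1}2(k-1)\le a$ vertices, and we are done.

Otherwise it suffices to show that no class has more than $hk$ vertices. If $v$ lies in such a class, colour $F-v$ and give $v$ a colour which occurs on $k$ of its twins. In any $k$-set containing $v$, we can replace $v$ by one of these twins. Hence $F\in\cK_\sigma$, a contradiction.

No $k$-graph on $r:=h^2k$ vertices lies in both $\cK_0$ and $\cK_1$. Indeed, some $k$-set would be monochromatic in both colourings, and so would be both an edge and a non-edge.

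Now let $F$ be a minimal uncolourable $k$-graph. For each map $\pi\colon V(F)\to\{0,1\}$, fix $\sigma$ and a set $O(\pi)\subseteq\pi^{-1}(\sigma)$ of size at most $a$ with $F[O(\pi)]\notin\cK_\sigma$. For each vertex $v$, let $\pi_v$ record the sides in some colouring of $F-v$, with $\pi_v(v)$ arbitrary. By the previous paragraph, any two of the maps $\pi_v$ differ in at most $2r$ places.

Fix a vertex $u$ and let $L_0:=\{\pi_u\}$. Let $L_{i+1}$ consist of all maps obtained from some $\pi\in L_i$ by changing its value at one vertex of $O(\pi)$. Let $Y$ be the union of the sets $O(\pi)$ over $\pi\in L_0\cup\dots\cup L_{2r}$. Then $|Y|\le a^{2r+2}$. Suppose that $v\notin Y$. Each of these maps $\pi$ differs from $\pi_v$ somewhere on $O(\pi)$, so the next level contains a map which is closer to $\pi_v$. Starting from $\pi_u$ we can decrease the distance $2r+1$ times, which is impossible. Hence $V(F)=Y$.
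\end{proof}

A crossing $k$-set is a \emph{guard set} if $k-1$ of its vertices have the same guard colour. It is a \emph{pair set} if it has the form $W+x+y$, where $W$ consists of $k-2$ apex vertices and $x,y$ are proper vertices on opposite sides. No set is of both types. Consider the following conditions on a colouring.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} A crossing $k$-set which is not a pair set is an edge if and only if it is a guard set.
\item\label{G2} Whether a pair set $W+x+y$ is an edge does not depend on $W$.
\item\label{G3} For each set $W$ of $k-2$ apex vertices, the bigraph $B_W$ is valid. Here $B_W$ consists of the proper vertices, with kinds and sides given by their colours, and $xy\in B_W$ if the pair set $W+x+y$ is an edge.
\end{enumerate}
When $k=2$ we have $W=\emptyset$ throughout. A colouring is \emph{good} if it satisfies \ref{G1}--\ref{G3}. Restrictions of good colourings are good. A colouring which is not good has a \emph{defect}, that is, a set of at most $s_0+2k$ vertices on which it is not good.

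Let $B$ be a bigraph and let $Z$ be a set of further vertices with guard colours. We write $H(B,Z)$ for the unique $k$-graph on $V(B)\cup Z$ for which the given colours form a colouring satisfying \ref{G1}, and in which a pair set $W+x+y$ is an edge exactly when $xy\in B$.

\begin{lemma}\label{lem:rigid}
Let $\chi$ and $\chi'$ be colourings of the same $k$-graph, and let $\chi$ be full. Then $\chi'$ uses every guard colour. If at least one of $\chi,\chi'$ satisfies \ref{G1}, then $\chi=\chi'$.
\end{lemma}

\begin{proof}
For each guard colour $j$ there is a $k$-set $Z_j\subseteq\chi^{-1}(j)$ on which $\chi'$ has a constant value $\pi(j)$. The status of $Z_j$ shows that $j$ and $\pi(j)$ have the same side. Let $i,j$ be distinct guard colours on the same side, and take one vertex from $Z_i$ and $k-1$ from $Z_j$. This $k$-set shows that $i,j$ are adjacent in $J$ if and only if $\pi(i),\pi(j)$ are equal or adjacent. So $\pi$ is injective by \ref{J1}, and hence is the identity by \ref{J2}. This proves the first assertion.

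Let $v$ lie outside the sets $Z_j$, and let $e_j$ consist of $v$ and $k-1$ vertices of $Z_j$. Suppose that $\chi$ and $\chi'$ put $v$ on different sides. Let $\sigma$ be the side opposite to the one assigned to $v$ by a colouring satisfying \ref{G1}. Then $e_j$ is an edge for every guard colour $j$ on side $\sigma$. The other colouring gives $v$ some colour $(i,\sigma)$, and $N[i]\cap V(J_0)$ must be empty or all of $V(J_0)$. This contradicts \ref{J1}. So both colourings put $v$ on the same side. The sets $e_j$ on this side determine the colour of $v$, again by \ref{J1}.
\end{proof}

\subsection{The property}

\begin{definition}
A $k$-graph $H$ satisfies $\bP_\Pi$ if it is colourable and every full colouring of every induced subgraph of $H$ is good.
\end{definition}

Lemma~\ref{lem:rigid} immediately gives the following.
\begin{equation}\label{eq:member}
\text{If $H$ has a colouring which is good or omits a guard colour, then $H\in\bP_\Pi$.}
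\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:core}{\rm(i)} and {\rm(ii)}]
The property $\bP_\Pi$ is hereditary. A full colouring which is not good remains so when restricted to a defect together with $t$ vertices of each guard colour. Hence $\bP_\Pi$ has witness size
\[
s:=\max\{s_1,\ ht+s_0+2k\}.
\]
For (i), let $\cF$ consist of the non-members on at most $s$ vertices.

For (ii), note that $\Pi$ and $\Pi'$ have the same colours, and that $\bP_{\Pi'}\subseteq\bP_\Pi$. Let $B_w$ be the bigraph whose board is the path in \ref{A3}, with two tags for each node and no other vertices. Let $Z$ contain $t$ vertices of each guard colour, and put $F_w:=H(B_w,Z)$. Clearly $F_w\notin\bP_{\Pi'}$.

Conversely, let $H\in\bP_\Pi\setminus\bP_{\Pi'}$. Some induced subgraph of $H$ has a full colouring which is good for $\Pi$ but not for $\Pi'$. So the board of its bigraph contains the path in \ref{A3}. Choose one edge from each node of this path and $t$ vertices of each guard colour. By \ref{R1}, \ref{G1} and \ref{G2}, these vertices induce $F_w$.
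\end{proof}

\section{Runs with few marked cells give efficient testers}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:core}{\rm(iii)}]
Let $0<\eps<1/2$, and let $\delta\le\eps$ be the bound on $d(B)$ in Lemma~\ref{lem:repair}. Put $\gamma:=c_1\eps^{ht+s_0+k}\delta$, where $c_1>0$ is a small constant. We show that, for a large constant $C_2$,
\begin{equation}\label{eq:removal}
\text{every $k$-graph $H$ with $d(H)\le\gamma^{C_2}$ is $8\eps$-close to $\bP_\Pi$.}
\end{equation}
This suffices. Indeed, take $\lceil2s\gamma^{-C_2}\rceil$ independent samples of $s$ vertices, and reject if one of them induces a non-member. By \ref{D2} this is an $(n,8\eps)$-tester with one-sided error, and (iii) follows on rescaling $\eps$.

Let $n:=|V(H)|$. If $H\notin\bP_\Pi$, then $d(H)\ge n^{-s}$. So we may assume that $\eps n\ge4s$. Apply Theorem~\ref{thm:sat} to the conditions defining a colouring, and use \ref{D1}. We find a map $\chi\colon V(H)\to\Omega$ which violates these conditions on at most $\gamma n^k$ sets. Changing these sets gives a $k$-graph $H_1$ of which $\chi$ is a colouring. By \ref{D3} we have $d(H_1)\le(s+1)\gamma$.

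\smallskip\noindent\textbf{Case 1:} \emph{Some guard colour is used fewer than $\eps n$ times.}
Give the vertices of this colour some other colour, and adjust the $k$-sets containing them so that we again have a colouring. At most $\eps n^k$ sets are changed, and the result lies in $\bP_\Pi$ by \eqref{eq:member}.

\smallskip\noindent\textbf{Case 2:} \emph{Every guard colour is used at least $\eps n$ times.}
Let $\xi:=\sum_Yn^{-|Y|}$, where $Y$ ranges over the defects of $\chi$. Adding $t$ new vertices of each guard colour to a defect gives a non-member of $\bP_\Pi$ on at most $s$ vertices. For each guard colour there are at least $(\eps n/2t)^t$ choices, and each resulting set arises from at most $2^s$ defects. Therefore
\begin{equation}\label{eq:xi}
\xi\le2^s(2t/\eps)^{ht}d(H_1)=O(c_1\eps^{s_0+k}\delta).
\end{equation}
In particular, at most $\eps n^k$ sets violate \ref{G1}.

Choose a set $W$ of $k-2$ apex vertices uniformly at random. There are at least $(\eps n/k)^{k-2}$ choices. Call a pair set $W'+x+y$ \emph{deviant} if its status differs from that of $W+x+y$. In this case $(W\cup W')+x+y$ is a defect with at most $2k-2$ vertices. There are at most $\xi n^{2k-2}$ such defects, and each arises in $O(1)$ ways. So the expected number of deviant sets is $O(\eps^{-k}\xi n^k)$.

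Suppose that there are at least $\eps n$ proper vertices. If $B_W[Y]$ is not valid and $|Y|\le s_0$, then $Y\cup W$ is a defect. Hence the expectation of $d(B_W)$ is $O(\eps^{-s_0-k}\xi)$. By \eqref{eq:xi} and Markov's inequality, we can fix $W$ such that $d(B_W)\le\delta$ and at most $\eps n^k$ sets are deviant. Let $B^*$ be the valid bigraph obtained from $B_W$ by Lemma~\ref{lem:repair}. If there are fewer than $\eps n$ proper vertices, let $B^*$ have no vertices instead.

Give all proper vertices outside $B^*$ a guard colour. Let $Z$ be the resulting set of guard vertices and put $H_2:=H(B^*,Z)$. Then $H_2\in\bP_\Pi$ by \eqref{eq:member}. A $k$-set on which $H_1$ and $H_2$ differ contains a recoloured vertex, or violates \ref{G1}, or is a pair set which is deviant or belongs to a changed pair of $B_W$. So there are at most $(2+1+1+3)\eps n^k$ such sets.

As $\gamma\le\eps$, this proves \eqref{eq:removal}.
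\end{proof}

\section{Runs with many marked cells force many queries}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:core}{\rm(iv)}]
We may assume that $\mu(x)\ge2$. Take an admissible board with at most $x$ nodes and a run $c_0,\dots,c_\ell$ with $\mu(x)$ marked terms, of which $c_0$ is the first and $c_\ell$ the last. By \eqref{eq:distinct} its cells are distinct. Let $r_i$ be the number of marked cells among $c_1,\dots,c_i$, and put $b:=r_\ell=\mu(x)-1$.

Remove all keys and stops. For $1\le j\le b$, give the $j$th marked cell after $c_0$ a new key $z_j$. Give $c_\ell$ a new stop as an out-neighbour. The steps are unchanged, so the resulting board $D$ is admissible.

\smallskip\noindent\textbf{Step 1:} \emph{Two distributions.}
We use the following \emph{roles}:
\begin{itemize}
\item $t$ guard roles for each guard colour;
\item a tag role $(\nu,\sigma)$ for each node $\nu$ of $D$ and each side $\sigma$;
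\item a point role $(i,\sigma)$ for each \emph{level} $i\in\{0,\dots,\ell\}$ and each side $\sigma$.
\end{itemize}
The number of roles is $R=O(x)$. Suppose that each of $n$ vertices is given a role and a string in $\{0,1\}^b$. We define a bigraph $B$ on the tags and points by joining the following pairs on opposite sides.
\begin{itemize}
\item Tags of roles $(\nu,0)$ and $(\nu',1)$, if $\nu=\nu'$ or $\nu\nu'$ is an arc of $D$.
\item A point of level $i$ and a tag of $c_i$.
\item A point and a tag of $z_j$, if the $j$th bit of the string of the point is $1$.
\item Points of levels $i$ and $i'$, if their strings agree in the first $r_{\min\{i,i'\}}$ bits.
\end{itemize}
Let $H:=H(B,Z)$, where $Z$ is the set of guard vertices, and let $\chi$ be its natural colouring. The status of a $k$-set depends only on the roles and strings of its vertices.

In the distribution $\mathcal N$, all roles and strings are independent and uniform. The distribution $\mathcal Y$ is defined in the same way, with one modification. We choose a uniformly random function $f\colon\{0,1\}^b\to\{0,1\}$, and a point of level $\ell$ with string $w$ is placed on side $f(w)$.

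\smallskip\noindent\textbf{Step 2:} \emph{Every $k$-graph drawn from $\mathcal Y$ satisfies $\bP_\Pi$.}
By \eqref{eq:member} it suffices to show that $B$ is valid. By heredity we may assume that all tag roles occur. Then \ref{R1} and \ref{R2} hold, the board is $D$, and $U(c_i)$ is the set of points of level $i$. The neighbours of such a point among the points depend only on its side and on the first $r_i$ bits of its string. This gives \ref{R3}. Points of level $\ell$ on opposite sides have different strings, so $c_\ell$ has no blocks, and \ref{R5} holds.

By \ref{A2}, any demanded pair $uv$ is demanded by a block $A$ of some $c_{i-1}$, where $1\le i\le\ell$ and, say, $u$ has level $i$. Let $i'$ be the level of $v$. As $u,v\in U(A)$, their strings agree in the first $r_{\min\{i-1,i'\}}$ bits. If $i'<i$ or $c_i$ is unmarked, this shows that $uv$ is an edge. Otherwise the condition on the key supplies agreement in bit $r_i$ as well. So \ref{R4} holds.

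\smallskip\noindent\textbf{Step 3:} \emph{A $k$-graph drawn from $\mathcal N$ is usually far from $\bP_\Pi$.}
Put $\eps:=(2R)^{-k}/2$. With probability tending to one as $n\to\infty$, every combination of a role and a string occurs at least $n/(2R2^b)$ times. Assume this, and suppose for a contradiction that $H'\in\bP_\Pi$ differs from $H$ in at most $\eps n^k$ sets.

Call the points of level at least $1$ \emph{deep}. We choose a random set $Y$ with one vertex of each role. For each role we first choose a string, and then a uniformly random vertex with that role and string. The strings are uniform and independent, except that all deep roles share the same string. A $k$-set with at most one deep point lies in $Y$ with probability at most $(2R/n)^k$. So we can fix $Y$ such that
\begin{equation}\label{eq:agree}
\text{$H[Y]$ and $H'[Y]$ agree on all $k$-sets with at most one deep point.}
\end{equation}

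Let $\chi'$ be a colouring of $H'$. For each $v\in Y$, the $k$-graphs $H$ and $H'$ coincide on $(Y\cap Z)+v$. So Lemma~\ref{lem:rigid} gives $\chi'(v)=\chi(v)$. Thus $\chi$ is a full colouring of $H'[Y]$, and hence a good one. Let $B'$ be the corresponding valid bigraph. By \eqref{eq:agree}, it agrees with $B$ except possibly on pairs of deep points. In particular, its board is $D$, the set $U(c_i)$ consists of the two points of level $i$, and each $U(z_j)$ contains all deep points or none.

We show by induction on $i$ that in $B'$ each point of level $i$ is adjacent to all points of level at least $i$ on the opposite side. For $i=0$ this follows from $r_0=0$. If it holds for $i-1$, then the two points of level $i-1$ form a block $A$, and $U(A)$ contains all points of level at least $i$. All the required pairs are demanded by $A$, so they are edges by \ref{R4}. For $i=\ell$ we conclude that $c_\ell$ has a block. This contradicts \ref{R5}.

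\smallskip\noindent\textbf{Step 4:} \emph{The distributions are hard to distinguish.}
Consider an $(n,\eps)$-tester with $q$ queries, where $n$ is large. By Steps 2 and 3, its acceptance probabilities under $\mathcal Y$ and $\mathcal N$ differ by at least $1/4$.

Reveal the string and the role of each vertex when it first appears in a query. Under both distributions the string is uniform. If this string has not appeared before, then the role is uniform too, independently of everything revealed so far. So the two executions can be coupled to agree until a string is repeated. At most $kq$ vertices are revealed, and hence
\[
\frac14\le\binom{kq}{2}2^{-b}.
\]
This gives $q\ge2^{\mu(x)/2}/(2k)$. Since $\eps=\Omega(x^{-k})$, the proof is complete.
\end{proof}

\section{Applications}\label{sec:appl}

It remains to choose suitable programs. We first note that computations can be recorded on small boards.

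\begin{lemma}\label{lem:board}
Consider a computation with $\ell$ moves which starts with finite stacks of total length $L$ and ends in the marked state. It is the sequence of configurations along a run in a board with $O(L+\ell+1)$ nodes which satisfies \ref{A1} and \ref{A2}. The board is admissible unless $\Pi$ has a banned word which occurs in stack $1$, as a consecutive subword, during the computation.
\end{lemma}

\begin{proof}
Represent each initial stack by a directed path of alternating letters and spacers, followed by one dummy letter node. Let the first cell point to the beginnings of these paths. For each move, let $v_i$ be the $i$-node which the current cell reaches through the first letter of stack $i$. Add a new cell, and at most eight further nodes, so that the new cell reaches $v_i$ through $w_i$ for $i=1,2$.

Clearly \ref{A1} holds. By \eqref{eq:distinct} different cells have different configurations, which gives \ref{A2}. Every letter node stores a suffix of a stack which occurs in the computation. A path as in \ref{A3} therefore gives an occurrence of the banned word, unless it ends at the dummy node. To exclude this, choose a dummy letter different from the last letter of the banned word. This is possible for alphabets with at least two letters, and we use no others.
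\end{proof}

Both our programs work in \emph{rounds}. The alphabet contains letters $1$ and $\bot$. The machine never removes the first $\bot$ of either stack, and treats the parts above these two letters as the two halves of the tape of a Turing machine. On entering the marked state, it checks that stack $1$ begins with $\bot$ and that stack $2$ begins with $1^j\bot$ for some $j\ge1$. If this is not the case, it stops or keeps reading forever, and never returns to the marked state. Otherwise it carries out a prescribed procedure with input $j$. If this procedure ends, the machine erases its work and returns to the marked state with $j+1$ in place of $j$. We call this part of the computation \emph{round $j$}.

Since $j$ increases, no marked configuration leads back to itself, so such a machine is a program. By \eqref{eq:run}, a run with $b+1$ marked terms contains complete rounds $j,\dots,j+b-1$ for some $j\ge1$.

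\subsection{Prescribing the query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
Let $\Pi$ have no banned word. In round $j$ it computes $g(1),g(2),\dots$ until it finds the least $x_j$ with $g(x_j)\ge j$. This takes at least $x_j$ moves.

Suppose that an admissible board with at most $x$ nodes has a run with $b+1\ge2$ marked terms. This run contains a complete round $j\ge b$, whose cells are distinct by \eqref{eq:distinct}. So $x\ge x_j$, and hence $g(x)\ge b$. Thus $\mu(x)\le g(x)+1$.

Conversely, the rounds $1,\dots,g(x)$ together take a number of moves which is polynomial in $x$. By Lemma~\ref{lem:board} there is $C$ such that $\mu(Cx^C)\ge g(x)$ for all $x\ge1$.

The theorem now follows from Theorem~\ref{thm:core}(i), (iii) and (iv). Here the assumption $g(x)\ge\lfloor\log x\rfloor$ absorbs the constants and the power of $1/\eps$.
\end{proof}

\subsection{Undecidability}
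Let $M_1,M_2,\dots$ be a standard enumeration of the Turing machines which start on an empty tape and may emit a signal at each time step. The set
\[
\mathrm{FIN}:=\{e: M_e\text{ emits only finitely many signals}\}
\]
is $\Sigma^0_2$-complete. This is the classical completeness of the finiteness problem for recursively enumerable sets, see~\cite[Chapter~IV]{Soa87}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reserve three letters $\mathsf a,\mathsf b,\mathsf c$, and put $w_e:=\mathsf a\,\mathsf b^e\,\mathsf c$. Let $\Pi$ be the following program without a banned word. In round $j$ it simulates $j$ steps of $M_e$, for each $e\le j$ in turn. If $M_e$ emits no signal at any time in $[j/2,j]$, then $\Pi$ places $w_e$ on top of stack $1$ and removes it again. The reserved letters are used for nothing else. Round $j$ takes a number of moves which is polynomial in $j$.

Let $\Pi_e$ be obtained from $\Pi$ by banning $w_e$, and let $\mu_e$ be the corresponding function $\mu$. By Theorem~\ref{thm:core}(i) and (ii), there is a finite family $\cF_0$, independent of $e$, such that
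\[
\bP_e:=\bP_{\Pi_e}=\Forb(\cF_0\cup\{F_{w_e}\}),
\]
and $F_{w_e}$ can be computed from $e$.

\smallskip\noindent\textbf{Case 1:} $e\in\mathrm{FIN}$.
There is $j_0$ such that $w_e$ is written in every round $j\ge j_0$. Suppose that a run of an admissible board contains such a round in full. Then stack $1$ of one of its cells begins with $w_e$, followed by a letter which is not reserved. Consider the walk of $1$-nodes which spells this occurrence, from $\mathsf a$ to $\mathsf c$. Its nodes are distinct, as they have different distances to the first node of kind $\mathsf c$. The spacer after $\mathsf c$ is not among them, since it points to a letter which is not reserved. By \ref{A1} the walk is therefore an induced path, contrary to \ref{A3}.

It follows that $\mu_e(x)\le j_0$ for all $x$. By Theorem~\ref{thm:core}(iii), $q^1_{\bP_e}$ is polynomially bounded.

\smallskip\noindent\textbf{Case 2:} $e\notin\mathrm{FIN}$.
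If $M_e$ emits a signal at time $r$, then $w_e$ does not occur during the rounds $r,\dots,2r$. Apply Lemma~\ref{lem:board} to these rounds, starting from the stacks $\bot$ and $1^r\bot$. We obtain $\mu_e(Cr^C)\ge r$, with $C$ independent of $r$. By Theorem~\ref{thm:core}(iv), there is $c>0$ such that
\begin{equation}\label{eq:exp}
q_{\bP_e}(\eps)\ge2^{\eps^{-c}}
\end{equation}
for arbitrarily small values of $\eps$. So $\bP_e$ is not easily testable.

\smallskip
This proves $\Sigma^0_2$-hardness for both kinds of error. For membership in $\Sigma^0_2$, note that $\Forb(\cF)$ is easily testable if and only if there is an integer $C$ such that, for all positive integers $n$ and $x$, some $(n,1/x)$-tester makes at most $Cx^C$ queries. Such a tester is a probability distribution on a finite set of decision trees, subject to finitely many linear inequalities with rational coefficients. Its existence is therefore decidable from $\cF,C,n,x$. The same applies to one-sided error.

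Finally, given a Turing machine $M$, let $M_e$ simulate $M$ and emit a signal at every time step until $M$ halts. If $M$ halts, we are in Case~1. If not, then the bound in Case~2 holds for every $r$, and so \eqref{eq:exp} holds for some $c>0$ and all small $\eps$. This reduces the halting problem to the promise problem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alo02} N.~Alon, \emph{Testing subgraphs in large graphs}, Random Structures Algorithms \textbf{21} (2002), 359--370.

\bibitem{AFKS00} N.~Alon, E.~Fischer, M.~Krivelevich, and M.~Szegedy, \emph{Efficient testing of large graphs}, Combinatorica \textbf{20} (2000), 451--476.

\bibitem{AFNS09} N.~Alon, E.~Fischer, I.~Newman, and A.~Shapira, \emph{A combinatorial characterization of the testable graph properties: it's all about regularity}, SIAM J. Comput. \textbf{39} (2009), 143--167.

\bibitem{AF15} N.~Alon and J.~Fox, \emph{Easily testable graph properties}, Combin. Probab. Comput. \textbf{24} (2015), 646--657.

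\bibitem{AS03} N.~Alon and A.~Shapira, \emph{Testing satisfiability}, J. Algorithms \textbf{47} (2003), 87--103.

\bibitem{AS05} N.~Alon and A.~Shapira, \emph{Linear equations, arithmetic progressions and hypergraph property testing}, Theory Comput. \textbf{1} (2005), 177--216.

\bibitem{AS06} N.~Alon and A.~Shapira, \emph{A characterization of easily testable induced subgraphs}, Combin. Probab. Comput. \textbf{15} (2006), 791--805.

\bibitem{AS08} N.~Alon and A.~Shapira, \emph{Every monotone graph property is testable}, SIAM J. Comput. \textbf{38} (2008), 505--522.

\bibitem{BS24} E.~Blais and C.~Seth, \emph{New graph and hypergraph container lemmas with applications in property testing}, Proceedings of the 56th Annual ACM Symposium on Theory of Computing, 2024.

\bibitem{CSY26} G.~Carenini, C.~Seth, and Y.~Yoshida, \emph{A quantitative container characterization of one-sided testability}, arXiv:2608.01523.

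\bibitem{CF13} D.~Conlon and J.~Fox, \emph{Graph removal lemmas}, Surveys in Combinatorics 2013; arXiv:1211.3487.

\bibitem{GS21} L.~Gishboliner and A.~Shapira, \emph{Removal lemmas with polynomial bounds}, arXiv:1611.10315.

\bibitem{GS19} L.~Gishboliner and A.~Shapira, \emph{Efficient removal without efficient regularity}, arXiv:1709.08159.

\bibitem{GS20} L.~Gishboliner and A.~Shapira, \emph{A generalized Tur\'an problem and its applications}, Int. Math. Res. Not. (2020), 3417--3452.

\bibitem{GS25} L.~Gishboliner and A.~Shapira, \emph{Polynomial property testing}, Computer Science Review \textbf{58} (2025), 100806.

\bibitem{GT22} L.~Gishboliner and I.~Tomon, \emph{On $3$-graphs with no four vertices spanning exactly two edges}, Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron, \emph{Property testing and its connection to learning and approximation}, J. ACM \textbf{45} (1998), 653--750.

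\bibitem{HN11} H.~Hatami and S.~Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011), 547--565.

\bibitem{JKKO} F.~Joos, J.~Kim, D.~K\"uhn, and D.~Osthus, \emph{A characterization of testable hypergraph properties}, arXiv:1707.03303.

\bibitem{OAI26} OpenAI, \emph{Polynomial removal fails for ordered binary matrices}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{RS09} V.~R\"odl and M.~Schacht, \emph{Generalizations of the removal lemma}, Combinatorica \textbf{29} (2009), 467--501.

\bibitem{Soa87} R.~I. Soare, \emph{Recursively enumerable sets and degrees}, Springer, Berlin, 1987.

\bibitem{Wan26} Z.~Wang, \emph{A four-by-four obstruction to polynomial removal for ordered binary matrices}, arXiv:2610.15370.

\bibitem{Zve02} I.~E. Zverovich, \emph{$r$-bounded $k$-complete bipartite bihypergraphs and generalized split graphs}, Discrete Math. \textbf{247} (2002), 261--270.

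\end{thebibliography}
\end{document}
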